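\documentclass{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\ev}{\mathbf 1_{\rm ev}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\qed{\hfill$\blacksquare$\medskip}

\begin{document}
\begin{center}
{\bf\LARGE Chaos in the delay equation with sine feedback\\[3pt] for all large values of the parameter}

\vskip 0.4cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Delay Differential Equation $x'(t)=-\alpha\sin x(t-1)$ has positive topological entropy for every sufficiently large $\alpha$. The chaotic solutions stay exponentially close to the symmetric solution of period four. They carry about $\sqrt\alpha/\log\alpha$ wave packets, which reproduce themselves with doubled phases. The drift in the neutral directions is kept bounded by a choice of these phases. The proof does not use a computer.
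\end{abstract}

\section{Introduction}

We study the scalar Delay Differential Equation (DDE)
\begin{equation}\label{eq:sine}
x'(t)=-\alpha\sin x(t-1),\qquad \alpha>0,
\end{equation}
in the phase space $C([-1,0],\R)$. It describes a first-order phase-locked loop with delay, and it is one of the simplest equations in which chaos is observed numerically \cite{SP,Sp}.

Szczelina and Zgliczy\'nski \cite{SZ} developed rigorous numerics with the aim of proving chaos in given DDEs. They obtained symbolic dynamics for delayed perturbations of a chaotic ODE, and pointed out that scalar equations are harder, because there the chaos has to be created by the delay itself. Equation \eqref{eq:sine} is of this kind. Moreover, it has a single parameter and a fixed nonlinearity, so there is nothing to tune.

In this work we show that \eqref{eq:sine} is chaotic on a whole half-line of parameters (Theorem~\ref{thm:main}): \emph{for every sufficiently large $\alpha$ there is a compact invariant set on which the time-one map has topological entropy at least $1/(4\sqrt\alpha\log\alpha)$.}

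The mechanism is an echo. For large $\alpha$ the solution of period four consists of plateaus separated by fronts. A perturbation is amplified exponentially before a front, and the amplification is undone after it. The quadratic term generated at the front has a different frequency, so it escapes this cancellation. For the frequency $\pi/3$ and an amplitude near $e^{-3\alpha/4}$, a wave packet produces in this way a copy of itself about $\alpha/2$ delays later, with its phase multiplied by $-2$.

This dynamics has neutral directions: the positions and carrier frequencies of the packets, and one Floquet mode of the periodic solution. In these directions even exponentially small errors could accumulate. We therefore place the packets in pairs, compute the resulting forces, and use the phases as controls.

The paper is divided as follows. In Section~\ref{sec:seq} we replace \eqref{eq:sine} by an equation for sequences. In Section~\ref{sec:lin} we invert its linear part and choose a norm. Section~\ref{sec:pack} is devoted to wave packets. In Section~\ref{sec:app} we apply these tools to prove the theorem.

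\subsection{The result in the context of earlier research}

Monotone feedback excludes chaos \cite{MS}. For specially constructed periodic nonlinearities, chaos was proved by Walther \cite{W2}, by Lani-Wayda \cite{LW} for sine-like functions, and by Lani-Wayda and Srzednicki \cite{LS} for piecewise linear ones. For the sine itself, the rigorous results known to us concern periodic solutions: the symmetric solutions of Kaplan and Yorke \cite{KY}, their Floquet multipliers and secondary bifurcations \cite{W1,DL}, and a computer-assisted existence proof \cite{Za}. We know of no earlier proof of chaos in \eqref{eq:sine} for any value of $\alpha$.

The closest result for another classical equation is the recent computer-assisted proof of chaos in the Mackey--Glass equation by H\'enot, Lessard and Mireles James \cite{HLM}. It holds in a neighbourhood of one point of the parameter space.

Several of our ideas have precedents. Transient linear growth recycled by a quadratic term is a known scenario in hydrodynamics \cite{TTRD}. Kuznetsov and Pikovsky \cite{KP} designed delay systems in which successive pulses double their phase, and studied them numerically. Weakly interacting chaotic pulses with drifting positions appear in the work of Turaev and Zelik \cite{TZ}. Steering a central direction by the choice of symbols is the principle behind blenders \cite{BD}.

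\subsection{Notation}

All objects depend on a large parameter $\lambda$. The letters $c,C$ denote positive constants independent of $\lambda$. For a sequence $w=(w_n)_{n\in\Z}$ we put
\[
(Sw)_n=w_{n-1},\quad (Jw)_n=(-1)^nw_n,\quad E=\tfrac12(I+J),\quad \hat w(z)=\sum w_nz^n .
\]
We write $\ev$ for the indicator of the even integers, and $\sigma_n=\re((1+i)i^n)$. Thus $\sigma_n=\pm1$ and $\sigma_n\sigma_{n-1}=(-1)^n$.

A \emph{multiplier} is a map $(w^1,\dots,w^r)\mapsto\big(\sum\mathsf k(n_1,\dots,n_r)\prod_j w^j_{n-n_j}\big)_n$. Its \emph{symbol} is $\sum\mathsf k\prod z_j^{n_j}$, where $z_j=e^{i\theta_j}$, and its output frequency is $z_1\cdots z_r$. It is \emph{tame} if $|\mathsf k|\le\exp(\lambda^C-\lambda^{-C}\sum|n_j|)$. Compositions of tame multipliers are tame. We use finitely many tame families, so we can fix a negative power $\mu$ of $\lambda$ such that for all of them
\begin{equation}\label{eq:tame}
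\sum|\mathsf k|\,e^{\mu\sum|n_j|}\le\lambda^C\max|\text{symbol}|+e^{-\lambda^2}.
\end{equation}
Indeed, bound $|\mathsf k|$ by the symbol when $\sum|n_j|\le1/\mu$, and use the decay elsewhere.

\begin{definition}
A map $F$ between sets of sequences has \emph{size} $s$, written $F\prec s$, if for some $C$
\[
|F(w)_n|\le\lambda^Cs,\qquad |F(w)_n-F(w')_n|\le\lambda^Cs\,\sup_{n'}e^{-\mu|n-n'|}|w_{n'}-w'_{n'}|.
\]
It is \emph{negligible} if it has a size that decays faster than every power of $\lambda$.
\end{definition}

The domains are balls of polynomial radius in the supremum norm. We also allow entries that lie in a Banach space and are located at real positions. By \eqref{eq:tame}, the size of a tame multiplier can be read off from its symbol.

Finally, let $F_\pm=\big((1\pm S^2)/2\big)^{\lfloor\lambda^2\rfloor}$. The symbol of $F_+$ is at most $\exp(-c\lambda^2\,{\rm dist}(z,\pm1)^2)$ in modulus, and the same holds for $F_-$ with $\pm i$. Suppose that a symbol is bounded by $e^{\lambda U}$, with $U$ a fixed Lipschitz function. After composition with $F_+$ (or $F_-$), on an argument or on the output, the size is $e^{\lambda\max U}$, where the corresponding frequency is restricted to $\pm1$ (or $\pm i$).

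\section{Description of solutions by sequences}\label{sec:seq}

\subsection{The periodic solution}

Rescaling time gives $x'(t)=-\sin x(t-\tau)$ with $\tau=\alpha$. The functions $u_n(s)=x(n\tau+s)$ satisfy
\begin{equation}\label{eq:lattice}
u_n'=-\sin u_{n-1}
\end{equation}
and the matching conditions $u_n(0)=u_{n-1}(\tau)$. Let $p,q$ solve
\[
p'=-\cos p\sin q,\qquad q'=\sin p\cos q,\qquad p(0)=-q(0)=\arccos e^{-\lambda/2}.
\]
Then $\cos p\cos q=e^{-\lambda}$, and $q$ increases to $-q(0)$ in the time
\[
\int\frac{dq}{\sin p\cos q}=\lambda+\log4+o(1).
\]
For every large $\tau$ we can choose $\lambda$ so that this time equals $\tau$. The formulas $u^*_0=p+q$, $u_1^*=p-q$, $u^*_{n+2}=-u_n^*$ then define the Kaplan--Yorke solution $x_*$ of period $4\tau$.

Put $a=\sin p\cos q$, $\tilde a=\cos p\sin q$ and $\Theta=\lambda/2+\log\cos q$. On $[0,\tau]$ we have
\[
0\le\Theta\le\lambda/2,\qquad\Theta(0)=\Theta(\tau)=0,\qquad|\tilde a|\le e^{-\Theta-\lambda/2}.
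\]
Also $\cos u_n^*=e^{-\lambda}+(-1)^n\Theta'$ and $\sin u_n^*=-\sigma_{n+1}(a+(-1)^n\tilde a)$. The substitution $u_n=u_n^*+\sigma_nv_n$ therefore gives
\begin{equation}\label{eq:v}
v'=S\big[(\Theta'+e^{-\lambda}J)\sin v+(a+\tilde aJ)(\cos v-1)\big],
\end{equation}
and the matching conditions become $v(0)=JSv(\tau)$. The leading linear part has the propagator $e^{\Theta S}$, which returns to the identity at $s=\tau$. This is the echo.

\subsection{A step over one delay}

Let $\delta=e^{-3\lambda/4}$. Let $\delta\Phi(w)$ be the value at $\tau$ of the solution of \eqref{eq:v} with $v(0)=\delta w$. Put
\[
\omega=z_1+z_2-z_1z_2,\qquad \Gamma(\theta_1,\theta_2)=\tfrac12\re\omega-\tfrac34 .
\]
With $\theta_3=\pi-\theta_1-\theta_2$ we have $\re\omega=\sum_{j=1}^3\cos\theta_j$. The formula for the sum of two cosines gives
\begin{equation}\label{eq:Gamma}
\Gamma\le-\big(|\sin(\theta_j/2)|-\tfrac12\big)^2,\qquad j=1,2,3 .
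\end{equation}
Let $Q$ be the bilinear multiplier with the symbol
\begin{equation}\label{eq:Q}
-\frac\delta2z_1z_2\int_0^\tau a\,e^{\Theta\omega}ds=-\frac12z_1z_2\,e^{\lambda(\omega/2-3/4)}\int_{q(0)}^{-q(0)}(\cos q)^\omega dq .
\end{equation}
This symbol is $O(\lambda e^{\lambda\Gamma}+\lambda\delta)$. The term $\lambda\delta$ is below every threshold that we use.

\begin{lemma}\label{lem:step}
There is a real polynomial $P$ with $P(1)=2$, $P(-1)=P(\pm i)=0$ and
\begin{equation}\label{eq:P}
P(z)=e^{-\lambda}z^2\int_0^\tau e^{2\Theta z}ds+O(\lambda e^{-\lambda}),\qquad|z|\le2,
\end{equation}
such that, also for complex $w$,
\[
JS\Phi(w)=JSw+P(S)w+JSQ(w,w)+R_0(w),\qquad R_0\prec e^{-0.085\lambda},\quad F_-R_0\prec e^{-0.12\lambda}.
\]
\end{lemma}

\textbf{Proof:} Put $v=\delta e^{\Theta S}y$. Then
\[
y'=Q_1y+Q_2(y,y)+Q_3(y,y,y)+Q_4(y).
\]
Here $Q_1=e^{-\lambda}SJe^{2\Theta S}$, the terms $Q_2$ and $Q_3$ come from $-av^2/2$ and $-\Theta'v^3/6$, and $Q_4$ is the rest. The term of order $r$ coming from $a$ or $\Theta'$ has the symbol $O(\delta^{r-1})e^{\Theta(\sum z_j-\prod z_j)}$. We use the inequality
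\[
\sum_{j=1}^r\cos\theta_j\le r\cos(\theta/r)\quad\text{if}\quad\sum\theta_j\equiv\theta \pmod{2\pi},\ |\theta|\le\pi .
\]
It is the Rayleigh bound for the cyclic shift twisted by $e^{i\theta}$. It gives $\re(\sum z_j-\prod z_j)\le(r+1)\cos\frac\pi{r+1}$, and the bound $3\cos\frac\pi6$ when $r=3$ and $\prod z_j=\pm i$. Hence
\[
Q_3\prec e^{-0.085\lambda},\qquad F_-Q_3\prec e^{-0.2\lambda},
\]
and the terms of orders $4$ and $5$ have size $e^{-0.2\lambda}$. For the other terms of $Q_4$, the bound $e^\Theta$ on the norm of $e^{\pm\Theta S}$ gives the size $e^{-\lambda/4}$.

By \eqref{eq:Gamma}, $Q_2\prec1$ and $F_-Q_2\prec e^{-0.042\lambda}$. Clearly $Q_1\prec1$ and $F_-Q_1\prec e^{-\lambda}$. Compositions of two of these operators, at arbitrary times $s,s'$, are small:
\begin{itemize}
\item $Q_1Q_1\prec e^{-\lambda}$, because $J$ exchanges $z$ and $-z$.
\item $Q_1Q_2$ and $Q_2(Q_1\cdot,\cdot)$ have size $e^{-\lambda/4}$. This follows from \eqref{eq:Gamma} and from $2-2t^2+(t-\frac12)^2\ge\frac14$ on $[0,1]$.
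\item $Q_2(Q_2(\cdot,\cdot),\cdot)$ satisfies both bounds found for $Q_3$. Its exponent is linear in $(\Theta(s),\Theta(s'))\in[0,\lambda/2]^2$. At the corner $(\lambda/2,\lambda/2)$ it is the cubic exponent, and at the other corners its real part is at most $3\lambda/4$.
\end{itemize}
Write $y=w+y_1+y_2$, where $y_1=\int_0^s(Q_1w+Q_2(w,w))$. Let $\mathcal Ay=\int_0^s(Q_1y+2Q_2(w,y))$. Then
\[
(I-\mathcal A)y_2=\int_0^s\big[Q_1y_1+Q_2(y_1,2w+y_1)+Q_2(y_2,2y_1+y_2)+Q_3+Q_4\big].
\]
Since $\mathcal A^2$ is exponentially small, $(I-\mathcal A)^{-1}\prec1$. The contraction principle gives $y_2\prec e^{-0.085\lambda}$. Applying $F_-$ to each term of the same equation gives $F_-y_2\prec e^{-0.127\lambda}$.

Finally, $JS\int_0^\tau Q_1$ is the multiplier whose symbol is the main term of \eqref{eq:P}. Its value at $1$ is $\int\cos q\,dq/\sin p=2+O(e^{-\lambda})$, and its values at $-1,\pm i$ are $O(\lambda e^{-\lambda})$. To obtain $P$, truncate its Taylor series at degree $\lambda^2$ and subtract a cubic polynomial.
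\qed

Put $\Ll=I-JS-P(S)$, and let $P_1$ be the polynomial $(1+z-P(z))/(1-z^2)$. For $y$ supported on the even integers,
\begin{equation}\label{eq:even}
\Ll y=P_1(S)(1-S^2)y .
\end{equation}

\subsection{Variable sampling times}

The solutions that we seek drift along the periodic orbit, so we let the sampling times drift with them. Fix $c_0=0.07$. Let $w,\gamma$ be real, polynomially bounded sequences, with $\gamma$ supported on the even integers. Define
\[
\Xi_0=0,\qquad\Xi_n-\Xi_{n-1}=e^{-c_0\lambda}(F_+\gamma)_n,\qquad\xi_n=-\frac{\delta\,\Xi_n}{2a(0)} .
\]
Then $|\xi_n-\xi_{n-1}|\le e^{-\lambda/4}$. For the norms $\|e\|_n=\sup_se^{-2|s-\xi_n|}|e(s)|$, integration shows that
\begin{equation}\label{eq:contr}
|e_n'|\le|e_{n-1}|\quad\Longrightarrow\quad\|e_n\|_n\le|e_n(\xi_n)|+0.6\,\|e_{n-1}\|_{n-1}.
\end{equation}
By contraction, \eqref{eq:lattice} has a solution on $\R$ with $u_n(\xi_n)=u_n^*(0)+\delta\sigma_nw_n$. We set
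\[
x(t)=u_n(t-n\tau)\quad\text{for}\quad n\tau+\xi_n\le t<(n+1)\tau+\xi_{n+1}.
\]

\begin{pro}\label{pro:sample}
There is a map $R(w,\gamma)$ with $R\prec e^{-0.08\lambda}$ and $F_-R\prec e^{-0.12\lambda}$ which has the following property. If
\begin{equation}\label{eq:main}
\Ll w+e^{-c_0\lambda}P_1(S)F_+\gamma=JSQ(w,w)+R(w,\gamma)
\end{equation}
holds at all large $n$, then $x$ is eventually $1$-Lipschitz and $x'(t)+\sin x(t-\tau)\to0$ as $t\to\infty$. The segments of $x$ eventually lie within $\lambda^Ce^{-\lambda/4}$ of the orbit of $x_*$.
\end{pro}

\textbf{Proof:} Fix $n$ and write $u_{n'}(\xi_n)=u^*_{n'}(0)+\delta\sigma_{n'}w^{(n)}_{n'}$. Compare $u(s)$ with $u^*(s-\xi_n)$ by means of \eqref{eq:contr}. For $|n'-n|\le\lambda^3$ and $|s-\xi_n|\le\lambda^Ce^{-\lambda/4}$ this gives
\begin{equation}\label{eq:slope}
u_{n'}'(s)=2a(0)\sigma_{n'}\ev(n')+O(\lambda^C\delta),
\end{equation}
with the corresponding Lipschitz bound in $(w,\gamma)$. Hence, on this window,
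\[
w^{(n)}=w+(\Xi-\Xi_n)\ev+(\text{a term of size }e^{-\lambda/4}).
\]
By \eqref{eq:contr}, the data outside the window influence $u_{n-1}(\xi_n+\tau)$ by a term of size $e^{-\lambda^2}$. Up to this term, the condition $u_n(\xi_n)=u_{n-1}(\xi_n+\tau)$ reads $w_n=(JS\Phi(w^{(n)}))_n$.

Now apply Lemma~\ref{lem:step}. By \eqref{eq:even}, the linear terms give the left side of \eqref{eq:main}. The sequence $(\Xi-\Xi_n)\ev$ is the image under $F_+$ of a sequence of size $e^{-c_0\lambda}$ on the window. So it changes $Q$ by a term of size $e^{-\lambda/4}$, by \eqref{eq:Gamma}. It changes $R_0$ by a term of size $e^{-0.15\lambda}$, by Cauchy's estimate. Collecting the remainders defines $R$, and \eqref{eq:main} at $n$ is equivalent to $u_n(\xi_n)=u_{n-1}(\xi_n+\tau)$.

If this holds for all large $n$, then \eqref{eq:contr} for $e_n=u_n-u_{n-1}(\cdot+\tau)$ gives $\|e_n\|_n\to0$. This proves the statement about $x'$. The last statement follows from $v=\delta e^{\Theta S}y$.
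\qed

\section{The linear part and the spectral weight}\label{sec:lin}

\subsection{Inversion up to the neutral modes}

\begin{lemma}\label{lem:green}
Let $\Delta(z)=(1-P(z))(1-P(-z))+z^2$ and $\Ll^\sharp=I+JS-P(-S)$. The fractions in
\[
G=\Ll^\sharp\frac{1-F_--F_+^2}{\Delta(S)}+(I-E)\frac{(1-S-P(-S))F_+^2}{\Delta(S)},\qquad
G_1=E\frac{(1+S-P(-S))(1-S^2)F_+}{\Delta(S)}
\]
are tame multipliers of size $1$, and
\begin{equation}\label{eq:inv}
\Ll G+P_1(S)F_+G_1=I-F_- .
\end{equation}
\end{lemma}

\textbf{Proof:} The polynomial $\Delta$ is even. Let $|z|=1$ and $t=\re z\ge0$. H\"older's inequality in \eqref{eq:P} gives $|P(z)|\le2e^{-\lambda(1-t)/2}+O(\lambda e^{-\lambda})$, while $P(-z)=O(\lambda e^{-\lambda})$. Since $|1+z^2|=2t$ and $t-e^{-\lambda(1-t)/2}$ is concave,
\[
|\Delta(z)|\ge\min(t,1-t)-O(e^{-\lambda/2}).
\]
Moreover $\Delta(1)=\Delta(i)=0$, $\Delta'(i)=2i+o(1)$, $\Delta'(1)=2-P'(1)+o(1)\le-1$ and $\Delta''=O(\lambda^2)$. Therefore $|\Delta(z)/(1-z^4)|\ge\lambda^{-C}$ on the circle, and hence on an annulus of width $\lambda^{-C}$. All three numerators vanish at $\pm1,\pm i$. This proves the first claim.

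From $SJ=-JS$ we get $\Ll\Ll^\sharp=\Delta(S)$. If $\hat f$ vanishes near $\pm1,\pm i$, then
\[
\Ll^\sharp\Delta(S)^{-1}(1-F_-)f=Gf+(1-S^2)^{-1}F_+G_1f .
\]
Applying $\Ll$ and using \eqref{eq:even} gives \eqref{eq:inv} for such $f$. The general case follows from the continuity of the symbols.
\qed

The part $F_-f$ missing in \eqref{eq:inv} drives the neutral mode $\sigma$. For any sequence $A$,
\begin{equation}\label{eq:cavity}
\big((I-JS)(\sigma A)\big)_n=\sigma_n(A_n-A_{n-1}).
\end{equation}

\subsection{The weight}

Define
\[
h(\kappa)=-\big(\cos(\tfrac\pi3+\kappa)-\tfrac12\big)^2,\qquad g(\kappa)=\sum_{n\ge1}2^{n-1}h\big((-\tfrac12)^n\kappa\big),\qquad g_A=g(\pi/6).
\]
Then $h(\kappa)=\Gamma(\frac\pi3+\kappa,\frac\pi3+\kappa)$, $g(-2\kappa)=2g(\kappa)+h(\kappa)$ and $-\kappa^2/2\le g\le0$. Let $W$ be the even $\pi$-periodic function equal to $\max(g(\theta-\pi/3),-c_0)$ on $[0,\pi/2]$.

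\begin{lemma}\label{lem:weight}
We have $-0.112<g_A<-c_0$. The function $\Sigma=\Gamma(\theta_1,\theta_2)+W(\theta_1)+W(\theta_2)$ satisfies:
\begin{enumerate}
\item[(a)] $\Sigma\le W(\theta_1+\theta_2)$, with equality only if $\theta_1=\theta_2=\pm(\pi/3+\kappa)$ and $|\kappa|<\pi/12$;
\item[(b)] if $\theta_1+\theta_2\equiv\pm\pi/2$, then $\Sigma\le g_A$, with equality only if $\theta_1=\theta_2=\pm\pi/4$.
\end{enumerate}
\end{lemma}

\textbf{Proof:} The first two terms of the series give
\[
g(\pi/6)<-0.0428-0.0275,\qquad g(-\pi/6)<-0.058-0.023,\qquad g(19^\circ)<-0.029 .
\]
Also $g_A\ge h(-\pi/12)-\pi^2/144>-0.112$. On each side of $0$, the function $g$ decreases with $|\kappa|$ for $|\kappa|\le\pi/3$. So $g<-c_0$ for $\pi/6\le|\kappa|\le\pi/3$.

With $\theta=\pi/3+\kappa$ we have $h''=4\cos^2\theta-\cos\theta-2<0$ for $|\kappa|\le\pi/12$. Hence $g+\frac12\cos\theta$ is strictly concave for $|\kappa|\le\pi/6$. For $\theta_j=\pi/3+\kappa_j$ with $|\kappa_j|\le\pi/6$, it follows that
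\begin{equation}\label{eq:conc}
\Gamma+g(\kappa_1)+g(\kappa_2)\le g(-\kappa_1-\kappa_2),\quad\text{with equality only if }\kappa_1=\kappa_2 .
\end{equation}

(a) Take $\theta_j\in(-\pi,\pi]$. If $W(\theta_j)=-c_0$ for some $j$, then $\Gamma<0$ and $\Sigma<-c_0$. Otherwise each $|\theta_j|$ equals $\pi/3+\kappa_j$ or $2\pi/3-\kappa_j$, where $|\kappa_j|<\pi/6$ and $W(\theta_j)=g(\kappa_j)$.

Suppose that the second form occurs. By \eqref{eq:Gamma}, $\Sigma<-0.073$ if $\kappa_j\le19^\circ$, and $\Sigma<-0.042-0.029$ if $\kappa_j>19^\circ$. Now let both angles have the first form. If their signs are opposite, \eqref{eq:Gamma} with $j=3$ gives $\Sigma<-0.13$. If their signs agree, \eqref{eq:conc} proves the claim.

(b) Let $\theta_1+\theta_2\equiv\pi/2$. Then $\Gamma=\frac12(\cos\theta_1+\sin\theta_1)-\frac34\le h(-\pi/12)$, and $\Gamma\le-\frac14$ unless both angles lie in $(0,\pi/2)$. If some $W(\theta_j)$ equals $-c_0$, then $\Sigma<g_A$, because $-c_0<-\pi^2/144\le2g(-\pi/12)$. Otherwise we use \eqref{eq:conc}.
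\qed

Let $W_\lambda$ be the Fej\'er mean of $W$ of order $\lfloor\lambda^2\rfloor$, so that $|W_\lambda-W|\le1/\lambda$. Let $V$ be the multiplier with the symbol $e^{\lambda W_\lambda}$. Both $V$ and $V^{-1}$ are tame and commute with $J$. We say that a sequence $w$ is \emph{measured in $\W$} when norms and sizes refer to $V^{-1}w$. The lemmas above give the following sizes:
\begin{equation}\label{eq:sizes}
\begin{array}{ll}
\W\hookrightarrow\ell^\infty:\ 1, & \ell^\infty\hookrightarrow\W:\ e^{c_0\lambda},\\[2pt]
G:\W\to\W:\ 1, & G_1:\W\to\ell^\infty:\ e^{-c_0\lambda},\\[2pt]
Q:\W\times\W\to\W:\ 1,\qquad & F_-Q:\W\times\W\to\ell^\infty:\ e^{g_A\lambda}.
\end{array}
\end{equation}

\section{Wave packets}\label{sec:pack}

\subsection{Basic definitions}

Let $z_0=e^{i\pi/3}$ and $z=z_0e^{i\kappa}$. Define the antilinear operator $\Lambda$ and the entire functions $H$ and $\psi$ by
\[
(\Lambda F)(\kappa)=\overline{F(-\bar\kappa/2)},\qquad H=z-\frac{z^2}2-\frac34-i\kappa,\qquad
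\psi=-\frac{i\sqrt3}{12}+\sum_{n\ge1}2^{n-1}\Lambda^n(H-H(0)).
\]
The series converges because $H'(0)=0$. We have $\psi=\Lambda(2\psi+H)$, and $\re\psi=g$ on $\R$.

Put $\psi_1=\psi+z/2$ and $\nu=-\psi_1''$. The functional equation gives $\psi''(0)=-3/4-i\sqrt3/12$, so $\nu(0)=1+i/\sqrt3$. On $\R$ we have $|H'''|\le5$, hence $|\psi'''|\le5/6$ and $|\nu'|\le4/3$. Therefore $\re\nu\ge0.6$ for $|\kappa|\le0.3$, and
\[
\re(1/\nu)\ge\frac{1-0.2}{4/3-0.2^2}>0.6\qquad\text{for }|\kappa|\le0.15 .
\]
Fix a small $u_0>0$, and let $\Omega$ be the complex $10u_0$-neighbourhood of $[-0.3,0.3]$. Then $\re(1/\nu)>0.6$ on $\Omega/2$. Let $\Hh$ be the space of bounded holomorphic functions on $\Omega$.

Choose cutoffs $\chi,\chi_1$ of Gevrey class $2$. The first equals $1$ on $[-0.29,0.29]$ and is supported in $(-0.3,0.3)$. The second equals $1$ on $[-0.27,0.27]$ and is supported in $(-0.29,0.29)$. Note that $\pi/12<0.27$, and that $W(\pi/3+\kappa)=g(\kappa)$ for $|\kappa|\le0.3$.

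\begin{definition}
Let $t\in\R$ and $B\in\Hh$. Take the real sequence whose transform on the upper half-circle is $\sqrt\lambda\,\chi(\kappa)e^{\lambda\psi(\kappa)}e^{it\kappa}B(\kappa)$, and set it to zero for $|n-t|>\lambda^3$. The result $\Pi(t,B)$ is the \emph{packet} with position $t$ and amplitude $B$.
\end{definition}

The discarded entries are $O(e^{C\lambda-c|n-t|^{1/2}})\|B\|$, so the truncation changes all our formulas only by $O(e^{-\lambda^{5/4}})$. The map $\Pi(t,\cdot):\Hh\to\W$ has size $1$.

Let $Z$ be the multiplier with the symbol $\lambda^{-1/2}\chi_1e^{-\lambda\psi}$ near $z_0$ and zero elsewhere, truncated in the same way. It maps $\W$ to complex sequences and has size $1$. For a complex sequence $\eta$ put $\Pi\eta=\sum_n\Pi(n,z_0^n\eta_n)$, and let $N=I-\Pi Z$. Up to the truncation error, the symbol of $N$ vanishes for $\big||\theta|-\pi/3\big|\le0.27$. These arcs contain all cases of equality in Lemma~\ref{lem:weight}. So, for arguments measured in $\W$,
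\begin{equation}\label{eq:inactive}
Q(N\cdot,\cdot)\prec e^{-c\lambda}\ \text{ in }\W,\qquad F_-Q(N\cdot,\cdot)\prec e^{(g_A-c)\lambda}\ \text{ in }\ell^\infty .
\end{equation}

\subsection{Products of packets}

The integral $I(\omega)=\int_{-\pi/2}^{\pi/2}(\cos q)^\omega dq$ is a Beta function and has no zeros for $\re\omega>0$. Put
\[
\mathcal K(\kappa,u)=-\frac{z^2I(2z\cos u-z^2)}{4\pi(z^2+z^{-2})},\qquad
\Psi(\kappa,u)=\psi_1(\kappa+u)+\psi_1(\kappa-u)-2\psi_1(\kappa),
\]
and, for $y\in\R$,
\[
T_y(B_1,B_2)=\Lambda\Big[\kappa\mapsto\sqrt\lambda\int_{-u_0}^{u_0}\mathcal K\,e^{\lambda\Psi+iyu}B_1(\kappa+u)B_2(\kappa-u)\,du\Big]\in\Hh .
\]

\begin{lemma}\label{lem:prod}
We have $\|T_y\|\le Ce^{-0.15y^2/\lambda}$ for $|y|\le\lambda^{0.6}$, and $\|T_y\|\le Ce^{-c\lambda^{0.2}}$ otherwise. Moreover,
\[
ZGJSQ\big(\Pi(t_1,B_1),\Pi(t_2,B_2)\big)=Z\Pi\Big(\frac{t_1+t_2+\lambda}2,\,T_{t_1-t_2}(B_1,B_2)\Big)+O(e^{-c\lambda})\|B_1\|\|B_2\| .
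\]
\end{lemma}

\textbf{Proof:} We have $\Psi=-\nu u^2+O(u^4)$. For $|y|\le\lambda^{0.6}$, move the contour to $u=iy/(2\lambda\nu)+v$ with $v$ real. The exponent becomes
\[
-\lambda\nu v^2-\frac{y^2}{4\lambda\nu}+O(\lambda|u|^4),
\]
and the ends contribute $O(e^{-c\lambda})$. This gives the first bound. For larger $|y|$, move the contour by $\pm ic\lambda^{-0.4}$.

Let $\mathfrak q$ be the value of $Q$ on the two packets. On the support of $\chi_1$, the numbers $P(\pm z)$ and the symbols of $F_\pm$ are $O(e^{-c\lambda})$. So, up to $O(e^{\lambda(g-c)})$, the transform of $GJS\mathfrak q$ there is
\[
\frac{-z\,\overline{\hat{\mathfrak q}(z_0^2e^{-i\kappa})}-z^2\,\hat{\mathfrak q}(z)}{1+z^2}.
\]
By Lemma~\ref{lem:weight}(a), the second term is $O(e^{\lambda(g-c)})$. With the same error, the convolution integral in the first term can be restricted to $\theta_{1,2}=\pi/3+\kappa'\pm u$, where $\kappa'=-\kappa/2$ and $|u|\le u_0$. By \eqref{eq:Q}, its exponent is
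\[
\lambda\big(\Psi(\kappa',u)+2\psi(\kappa')+H(\kappa')\big)+i(t_1+t_2+\lambda)\kappa'+i(t_1-t_2)u .
\]
The remaining factors make up $\mathcal K$. The identity $\psi=\Lambda(2\psi+H)$ finishes the proof.
\qed

\subsection{A packet that reproduces itself}

\begin{lemma}\label{lem:soliton}
There are a real $t_*=O(1)$ and $B_*\in\Hh$, with $c\le|B_*|\le C$, such that $\T_y=e^{-it_*\kappa}T_y$ satisfies $\T_0(B_*,B_*)=B_*$. The antilinear operator $M=2\T_0(B_*,\cdot)$ preserves a splitting
\[
\Hh=\C B_*\oplus\C\,i\kappa B_*\oplus\Hh_s
\]
with uniformly bounded projections, and
\[
MB_*=2B_*,\qquad M(\zeta i\kappa B_*)=\bar\zeta i\kappa B_*,\qquad\|M^n|_{\Hh_s}\|\le C(2/3)^n .
\]
The coefficient $\pi_c\beta$ of $i\kappa B_*$ in $\beta$ equals $-i(\beta/B_*)'(0)+o(1)\|\beta\|$.
\end{lemma}

\textbf{Proof:} By Laplace's method, $T_0$ is within $O(\lambda^{-1/2})$ in norm of the map $(B_1,B_2)\mapsto\Lambda(\mathcal K_0B_1B_2)$. Here $\mathcal K_0=\mathcal K(\cdot,0)\sqrt{\pi/\nu}$ has no zeros on $\overline\Omega/2$. For $B=e^F$ the limit equation is
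\[
(I-2\Lambda)F+it\kappa=\Lambda\log\mathcal K_0 .
\]
The operator $\Lambda$ is compact, and $2\Lambda(b\kappa^n)=2(-\frac12)^n\bar b\kappa^n$. Hence the left side, as a map of $(F,t)\in\{\im F'(0)=0\}\times\R$, is injective and has index zero. It is therefore an isomorphism onto $\Hh$, and the implicit function theorem gives $B_*$ and $t_*$.

The two identities for $M$ are exact, because $\mathcal K$ and $\Psi$ are even in $u$. After division by $B_*$, the linear operator $M^2$ converges in norm to $F\mapsto4F(\cdot/4)$. Its nonzero eigenvalues $4,1,\frac14,\dots$ are simple. The remaining claims follow from the continuity of spectral projections.
\qed

Put $\ell=\lambda/2+t_*$. By the last two lemmas, the packet $\Pi(t,e^{i\varphi}B_*)$ produces $\Pi(t+\ell,e^{-2i\varphi}B_*)$.

\subsection{Forces in the neutral directions}

Choose $d\in[\log\lambda,\log\lambda+1]$ with $\sqrt3\,d^2/20\equiv\pi/4\pmod{2\pi}$. Put
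\[
D=d\sqrt\lambda,\qquad\varepsilon=De^{-d^2/4},
\]
and let $K$ be the even integer with $1\le2^{-K}D<4$. Note that $e^{-cd^2}$ is negligible and that $C^K$ is polynomial in $\lambda$. Define
\[
b_0^\pm=B_*,\qquad b^\pm_{r+1}=2\T_{\pm2^{-r}D}(b_r^\pm,B_*),\qquad B^\pm=\varepsilon^{-1}e^{\pm i2^{-K}D\kappa}b_K^\pm .
\]

\begin{lemma}\label{lem:force}
We have $b_1^+=b_1^-=O(e^{-0.15d^2})$, and $\|b_r^\pm\|\le\lambda^Ce^{-0.1875d^2}$ for $2\le r\le K$. Moreover $\|B^\pm\|\le C$ and $\pi_cB^\pm=\pm e^{i\pi/4}+o(1)$.
\end{lemma}

\textbf{Proof:} The first sentence follows from Lemma~\ref{lem:prod} and the symmetry $u\mapsto-u$. Define the uniformly bounded functions
\[
H_0=0,\qquad H_{r+1}=\Lambda(H_r+4^{-r-1}/\nu),
\]
and write $b_r^\pm=2^rB_*e^{-d^2H_r}(1+e_r)$. As long as $\|e_r\|\le1$, Cauchy's estimate gives
\[
b_r^\pm(\kappa+u)B_*(\kappa-u)=2^rB_*(\kappa)^2e^{-d^2H_r(\kappa)}\big(1+e_r(\kappa)+O(d^2|u|e^{Cd^2|u|})\big).
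\]
Integrating over the contour of Lemma~\ref{lem:prod}, we get $e_{r+1}=\Lambda e_r+O(d^3\lambda^{-1/2})$. Thus $e_K=o(1)$.

Next, $H_K=\sum_{r<K}4^{-r-1}\Lambda^{K-r}(1/\nu)$. Since $K$ is even and $1/\nu(0)=(3-i\sqrt3)/4$,
\[
H_K=\frac4{15\,\nu(0)}+\frac1{15\,\overline{\nu(0)}}+O(2^{-K})=\frac14-\frac{i\sqrt3}{20}+O(2^{-K}).
\]
Hence $B^\pm=2^KD^{-1}e^{i\pi/4}e^{\pm i2^{-K}D\kappa}B_*(1+o(1))$. It remains to apply the formula for $\pi_c$.
\qed

\begin{lemma}\label{lem:cav}
For $\Pi=\Pi(t,e^{i\varphi}B_*)$ we have
\[
e^{-g_A\lambda}\sum_n\sigma_n\big(F_-JSQ(\Pi,\Pi)\big)_n=\re\big(c(t)e^{2i\varphi}\big)+O(e^{-c\lambda}),\qquad1\le|c(t)|\le\lambda .
\]
For two such packets at distance at least $D$, the sequence $e^{-g_A\lambda}F_-Q(\Pi_1,\Pi_2)$ is negligible.
\end{lemma}

\textbf{Proof:} Let $\mathfrak q=Q(\Pi,\Pi)$. Since $S^2\sigma=-\sigma$, the sum over $n$ equals
\[
\sum\sigma_n\mathfrak q_n=\re\big((1+i)\hat{\mathfrak q}(i)\big).
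\]
By Lemma~\ref{lem:weight}(b), only a neighbourhood of $\theta_1=\theta_2=\pi/4$ matters in the integral for $\hat{\mathfrak q}(i)$. There $\chi=1$, the integrand is proportional to $e^{2i\varphi}$, and $\re\nu>0$. The factors $B_*$ and $I(\omega)$ do not vanish. Laplace's method gives a modulus comparable to $\sqrt\lambda\,e^{g_A\lambda}$.

For two packets, the filter restricts the output frequency to a small neighbourhood of $\pm i$. The same integral now contains $e^{iyu}$ with $|y|\ge D$. Moving the contour by $\pm icd/\sqrt\lambda$ gains a factor $e^{-cd^2}$.
\qed

\section{Application: chaos for all large parameters}\label{sec:app}

\begin{theorem}\label{thm:main}
There is $\alpha_0$ with the following property. Let $\alpha\ge\alpha_0$, and let $\mathcal S$ consist of the segments of all solutions $x:\R\to\R$ of \eqref{eq:sine} that stay within $e^{-\alpha/5}$ of the Kaplan--Yorke orbit of period four. Then $\mathcal S$ is compact and invariant, and the time-one map on $\mathcal S$ satisfies
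\[
h_{\rm top}\ge\frac1{4\sqrt\alpha\,\log\alpha}.
\]
\end{theorem}

We first solve \eqref{eq:main} for arbitrary phases, with the neutral variables cut off. Then we select phases for which the cutoff is never used.

\subsection{Solutions with prescribed phases}

Let $m=\lfloor\lambda/(10D)\rfloor$. In the \emph{generation} $k\ge0$ we use the $2m$ positions
\[
t_{k,2l-1}=k\ell+3lD,\qquad t_{k,2l}=k\ell+3lD+D,\qquad1\le l\le m .
\]
The indices $2l-1$ and $2l$ are \emph{partners}, and $j'$ denotes the partner of $j$. Apart from partners in the same generation, any two positions are at least $2D$ apart. For $\varphi\in(\R/2\pi\Z)^{2m}$ put $\varphi_k=(-2)^k\varphi$, with components $\varphi_{kj}$.

The \emph{child along $j$} of a packet $\Pi(t_{kj}+y,b)$, where $|y|\le2D$, is the packet
\[
\Pi\big(t_{k+1,j}+y/2,\ 2\T_y(b,e^{i\varphi_{kj}}B_*)\big).
\]
The descendant of order $K$ lies within distance $8$ of $t_{k+K,j}$. We \emph{merge} it, that is, we regard it as a packet at $t_{k+K,j}$ whose amplitude has the extra factor $e^{i2^{-K}y\kappa}$.

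The unknowns are $\beta_{kj}\in\Hh$, a complex sequence $\eta$, and real sequences $\rho,\gamma,A$. We measure $\rho$ in $\W$ and write $\zeta_{kj}=\pi_c\beta_{kj}$. Put $\varepsilon_1=e^{-0.26d^2}$. Let $w$ be the sum of $N\rho+e^{g_A\lambda}\sigma A$ and the following packets.
\begin{enumerate}
\item[(i)] The \emph{main packets} $\Pi(t_{kj},e^{i\varphi_{kj}}(B_*+\varepsilon\beta_{kj}))$.
\item[(ii)] The descendants of orders $1,\dots,K-1$ of $\Pi(t_{kj'},e^{i\varphi_{kj'}}B_*)$ along $j$. The first descendant is common to the two partners and is counted once.
\item[(iii)] The packets $\Pi(n,\varepsilon_1z_0^n\eta_n)$, $n\in\Z$. If the nearest $t_{kj}$ is within $2D$ of $n$, we also include the descendants of orders $1,\dots,K-1$ along $j$. Ties are broken arbitrarily.
\end{enumerate}
Let $\varepsilon e^{i\varphi_{kj}}s_{kj}$ be the total amplitude of the descendants of order $K$, from (ii) and (iii), that are merged at $t_{kj}$. Then $s_{kj}=0$ for $k<K$. For $k\ge K$, antilinearity and the evenness of $K$ give
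\begin{equation}\label{eq:source}
s_{kj}=e^{i(\varphi_{k-K,j'}-\varphi_{k-K,j})}B^\pm+\text{a negligible term},
\end{equation}
with the sign $+$ for odd $j$.

Let $w^\flat$ be the sum of the descendants included in (ii) and (iii) and of the packets
\[
\Pi\big(t_{kj},e^{i\varphi_{kj}}(B_*+\varepsilon M\beta_{k-1,j}+\varepsilon s_{kj})\big),\qquad k\ge1 .
\]
Finally, put $f=JSQ(w,w)+R(w,\gamma)+e^{g_A\lambda}P(S)(\sigma A)$. We impose the equations
\begin{equation}\label{eq:system}
\begin{gathered}
\rho=Gf-w^\flat,\qquad\varepsilon_1\eta=Z(Gf-w^\flat),\qquad\gamma=e^{c_0\lambda}G_1f,\\
\beta_{kj}=M\beta_{k-1,j}+s_{kj}\quad(k\ge1),\qquad A_n-A_{n-1}=e^{-g_A\lambda}\sigma_n(F_-f)_n\quad(n\ge1).
\end{gathered}
\end{equation}
If they hold, then $\Pi(\varepsilon_1\eta)+N\rho=\rho$. So $w$ equals $Gf+e^{g_A\lambda}\sigma A$ plus the main packets of generation $0$, which have finite support. By \eqref{eq:inv} and \eqref{eq:cavity}, \emph{the system \eqref{eq:system} implies \eqref{eq:main} at all large $n$}.

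We write \eqref{eq:system} as a fixed point problem. The component of $\beta$ in $\C B_*$ is the unique bounded solution of its recursion. The other components of $\beta$ start from zero at $k=0$, and $A_n=0$ for $n\le0$.

Let $L$ be an even integer comparable to a large power of $\lambda$. After summing the recursions for $\zeta_{kj}$ and $A_n$, we retract each result radially onto the disc of radius $2L^2$. We call this the \emph{truncated system}. We denote by $X_k\in\C^{2m}\times\R$ the vector $((\zeta_{kj})_j,A_{\lfloor k\ell\rfloor})$ before the retraction.

A \emph{cube of order $k$} is a closed dyadic cube of side $2\pi2^{-k}$ in the torus. The map $\varphi\mapsto\varphi_k$ sends it onto the whole torus and preserves the normalized measure.

\begin{pro}\label{pro:fix}
There is $C_1$, independent of $L$, such that for $L\ge\lambda^{C_1}$ the truncated system has a solution for every $\varphi$, with all unknowns polynomially bounded. Moreover:
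\begin{enumerate}
\item[(a)] on a cube of order $k$, the vector $X_k$ varies by at most $\lambda^{C_1}$;
\item[(b)] before the retraction, $|\zeta_{kj}|$ and $|A_n|$ change by at most $\lambda^{C_1}$ during one generation;
\item[(c)] for even $k$ we have $|X_{k+L}-X_k-Y_k(\varphi_k)|\le\lambda^{C_1}$, where $Y_k(\vartheta)$ has the components
\[
\sum_{r=0}^{L-1}\mathsf C^r\big(\pi_cB^\pm\,e^{i(-2)^r(\vartheta_{j'}-\vartheta_j)}\big)\quad(1\le j\le2m),\qquad
\sum_{r=0}^{L-1}\sum_{j}\re\big(c(t_{k+r,j})e^{2i(-2)^r\vartheta_j}\big),
\]
and $\mathsf C$ denotes complex conjugation.
\end{enumerate}
\end{pro}

\textbf{Proof:} We work on the ball where $\eta,\rho,\gamma,A,\zeta$ and the other two components of $\beta$ are bounded by $2L^2$. In the estimates of size, the numbers $e^{i\varphi_{kj}}$ count as additional variables located at $t_{kj}$.

\emph{Step 1: the terms $f$ and $w^\flat$.} Let $\Pi_{kj}=\Pi(t_{kj},e^{i\varphi_{kj}}B_*)$ and $w^0=\sum\Pi_{kj}$. Since $g_A<-c_0$, the difference $w-w^0-N\rho$ is negligible in $\W$. So are $R$ and $e^{g_A\lambda}P(S)(\sigma A)$. Also $F_-P(S)\prec e^{-\lambda}$ by \eqref{eq:P}, and $e^{-g_A\lambda}F_-R$ is negligible because $g_A>-0.112$. Using \eqref{eq:sizes}, \eqref{eq:inactive} and Lemma~\ref{lem:cav}, we obtain, up to negligible terms,
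\begin{equation}\label{eq:lead}
f=JSQ(w^0,w^0),\qquad w^\flat=\sum_{k\ge1,\,j}\Pi_{kj},\qquad e^{-g_A\lambda}F_-f=e^{-g_A\lambda}\sum_{k,j}F_-JSQ(\Pi_{kj},\Pi_{kj}).
\end{equation}
The first two relations hold in $\W$, and the third in $\ell^\infty$.

\emph{Step 2: $Z(Gf-w^\flat)\prec e^{-0.27d^2}$.} All terms of $f$ other than products of two packets have size $e^{-c\lambda}$ in $\W$. By tameness, only polynomially many such products matter at a given site. We apply Lemma~\ref{lem:prod} to each of them. The sequence $w^\flat$ was defined so as to cancel:
\begin{itemize}
\item the square of each main packet, to first order in $\varepsilon$;
\item the product of two partners, to order zero in $\varepsilon$;
\item the product of a packet of type (ii) or (iii) with each main packet that defines a child of it, to order zero in $\varepsilon$.
\end{itemize}
Each remaining product has size $e^{-\varsigma d^2}$, with $\varsigma$ as follows.
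\begin{center}
\begin{tabular}{|l|l|}
\hline
product & $\varsigma$\\ \hline
higher orders in $\varepsilon$ of the cancelled products & $0.25+0.15$\\
other pairs of main packets (distance $\ge2D$) & $0.6$\\
type (ii), order $1$, with another main packet (distance $\ge2D$) & $0.6$\\
type (ii), order $\ge2$, with another main packet (distance $\ge3D/4$) & $0.1875+0.084$\\
type (iii) with another main packet (distance $\ge D/2$) & $0.26+0.0375$\\
two packets of types (ii) or (iii) & $0.15+0.15$\\ \hline
\end{tabular}
\end{center}
All these numbers exceed $0.27$. Hence the new value of $\eta$ is negligible.

\emph{Step 3: the fixed point.} By \eqref{eq:source} and Steps 1--2, the new values of $\rho,\eta,\gamma$, the sources $s_{kj}$ and the increments of $A$ all have the same form. Each is a function of the phases alone, of size $1$ with an exponent independent of $L$, plus a negligible map. Thus the truncated system maps the ball into itself.

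We give the ball the complete metric defined by $\sup_ne^{-\mu\max(n,0)}|\cdot_n|$. In this metric a negligible map has a negligible Lipschitz constant. Solving the recursions costs at most a factor $C/\mu$, and the retraction is $1$-Lipschitz. So the map is a contraction.

If $\varphi,\tilde\varphi$ lie in one cube of order $k$, then for all $r\ge0$
\[
|e^{i\varphi_{rj}}-e^{i\tilde\varphi_{rj}}|\le2\pi\min(1,2^{r-k})\le2\pi e^{\mu\ell(r-k)}.
\]
The two fixed points, and the sums before retraction, are therefore within $\lambda^Ce^{-\mu\ell k}$ in the weighted metric. This gives (a). Statement (b) is the bound on the increments.

For (c), sum the relation $\zeta_{kj}=\bar\zeta_{k-1,j}+\pi_cs_{kj}$ using \eqref{eq:source}. Then sum the increments of $A$ using \eqref{eq:lead} and Lemma~\ref{lem:cav}. The negligible terms contribute $o(1)$. The ends of the block contribute a power of $\lambda$ that does not depend on $L$.
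\qed

\subsection{Selection of the phases}

Fix $L=2\lceil\lambda^{2C_1+12}\rceil$. We call a cube of order $k\in L\Z$ \emph{good} if $|X_k|\le L^2$ on it. The cube of order $0$ is good, since $X_0=0$.

\begin{lemma}\label{lem:control}
Every good cube of order $k$ contains at least $\lambda^{-2}4^{mL}$ good cubes of order $k+L$.
\end{lemma}

\textbf{Proof:} Let $\mathbf n=(n_1,\dots,n_{2m},n_A)$ be a unit vector, and put $U=\langle\mathbf n,Y_k\rangle$, with the real scalar product. The function $U$ has mean zero. It is the sum of $3m$ mutually orthogonal series with frequencies $\pm2^r$, in the variables $\vartheta_{2l}-\vartheta_{2l-1}$ and $2\vartheta_j$.

By Lemma~\ref{lem:force}, the coefficients of the series in $\vartheta_2-\vartheta_1$ have moduli $|i\bar n_1-n_2|$ for even $r$ and $|i\bar n_1+n_2|$ for odd $r$, up to $o(|n_1|+|n_2|)$. The squares of these two numbers add up to $2|n_1|^2+2|n_2|^2$. The same holds for the other pairs. The coefficients of the series in $2\vartheta_j$ have moduli at least $|n_A|$. Hence $\|U\|_2^2\ge cL$.

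A trigonometric series with frequencies $\pm2^r$ satisfies $\|\cdot\|_4\le C\|\cdot\|_2$ \cite[Ch.~V, \S8]{Zy}. So $\|U\|_4\le C\sqrt m\,\|U\|_2$, and H\"older's inequality gives $\|U\|_1\ge c\|U\|_2/m$. The negative part of $U$ has integral $\|U\|_1/2$. By the Cauchy--Schwarz inequality, $U\le-\|U\|_1/4$ on a set of measure at least $c/m^2$. Since $m\le\sqrt\lambda$, we conclude that
\[
U\le-\sqrt L/\lambda\quad\text{on a set of measure at least }\lambda^{-2}.
\]

Let $X$ be the value of $X_k$ at the centre of the good cube. Note that $|Y_k|\le\lambda^2L$. If $|X|\le L^2/2$, all subcubes are good by Proposition~\ref{pro:fix}. Otherwise take $\mathbf n=X/|X|$. At least $\lambda^{-2}4^{mL}$ subcubes contain a point $\varphi$ with $U(\varphi_k)\le-\sqrt L/\lambda$. At such a point
\[
|X+Y_k(\varphi_k)|\le|X|-\sqrt L/\lambda+\lambda^4\le L^2-3\lambda^{C_1}.
\]
By parts (a) and (c) of Proposition~\ref{pro:fix}, these subcubes are good.
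\qed

Call $\varphi$ \emph{admissible} if it lies in good cubes of all orders $0,L,2L,\dots$. For such $\varphi$, Proposition~\ref{pro:fix}(b) shows that the retraction is never active. So \eqref{eq:system} holds, and Proposition~\ref{pro:sample} applies to the associated function $x$.

\subsection{Proof of Theorem~\ref{thm:main}}

The set $\mathcal S$ is invariant by definition, and compact by the Arzel\`a--Ascoli theorem.

Fix an integer $p\ge1$ and a large multiple $k$ of $L$. Iterating Lemma~\ref{lem:control}, we find $(\lambda^{-2}4^{mL})^p$ admissible points, one from each of as many cubes of order $k+pL$ inside a single cube of order $k$.

Suppose that two of these points have all components of $\varphi_r$ within distance $1$ for $k\le r\le k+pL$. Then their $\varphi_k$ are within $2^{-pL}$, so the images of their cubes are adjacent. Keeping a fraction $9^{-m}$ of the points, we may therefore assume that any two of them, $\varphi$ and $\tilde\varphi$, satisfy
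\begin{equation}\label{eq:sep}
{\rm dist}(\varphi_{rj},\tilde\varphi_{rj})>1\quad\text{for some $j$ and some }k\le r\le k+pL .
\end{equation}

Let $x,\tilde x$ be the corresponding functions. Translate each in time so that its sampling time with the index $n_1=\lfloor k\ell-\lambda^4\rfloor$ is $0$, and normalize $\Xi_{n_1}=\tilde\Xi_{n_1}=0$. We claim that, for large $k$,
\[
\sup_{[0,T]}|x-\tilde x|>\delta e^{-\lambda},\qquad\text{where }T=(\tau+1)(pL\ell+3\lambda^4).
\]
Suppose not. Compare $x$ and $\tilde x$ at the sampling times of $x$, using \eqref{eq:slope}. As long as $\Xi_n-\tilde\Xi_n$ is polynomially bounded, we get
\[
w_n-\tilde w_n+(\Xi_n-\tilde\Xi_n)\ev(n)=O(e^{-\lambda/5}).
\]
The sequences $w,\tilde w$ are polynomially bounded and the increments of $\Xi,\tilde\Xi$ are small. So this relation keeps $\Xi_n-\tilde\Xi_n$ polynomially bounded, and it holds on the whole interval. Consequently $(1-S^2)(w-\tilde w)=O(e^{-0.06\lambda})$ there.

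Let $\chi_0\not\equiv0$ be a Gevrey cutoff supported in $(-0.1,0.1)$. The truncated multiplier $Z_0$ with the symbol $\lambda^{-1/2}\chi_0e^{-\lambda\psi}/(1-z^2)$ has size $e^{0.005\lambda}$ on $\ell^\infty$. Hence $Z_0(1-S^2)(w-\tilde w)=o(1)$ near the positions of the generations $k,\dots,k+pL$.

On the other hand, $Z_0(1-S^2)$ has size $1$ on $\W$, and it annihilates $N\rho$ up to the truncation error. It maps $\Pi_{rj}$ to $e^{i\varphi_{rj}}$ times the sequence with the transform $\chi_0e^{it_{rj}\kappa}B_*$. That sequence has $\ell^2$ norm at least $c$ and is $O(e^{-c|n-t_{rj}|^{1/2}})$. It follows that $e^{i\varphi_{rj}}-e^{i\tilde\varphi_{rj}}=o(1)$ in all these generations. This contradicts \eqref{eq:sep} and proves the claim.

Now let $k\to\infty$ along a subsequence, with $\lambda$ and $p$ fixed. By Proposition~\ref{pro:sample}, the translated functions converge to exact solutions on $\R$. After rescaling time, their segments lie in $\mathcal S$. We obtain at least $9^{-m}(\lambda^{-2}4^{mL})^p$ solutions that are pairwise $\delta e^{-\lambda}$-separated on $[0,T]$. Letting $p\to\infty$ gives
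\[
h_{\rm top}\ge\frac{mL\log4-2\log\lambda}{(1+1/\tau)L\ell}=\frac{(1+o(1))\log4}{5\sqrt\lambda\,\log\lambda}.
\]
Since $\alpha=\lambda+O(1)$ and $\log4>5/4$, the theorem follows.
\qed

\subsection{A comment about the scope of the result}

The substitution $x\mapsto x+\pi$ changes the sign of $\alpha$, so \eqref{eq:sine} is chaotic whenever $|\alpha|\ge\alpha_0$. We have not estimated $\alpha_0$, and we do not expect the entropy bound to be sharp.

The solutions constructed here are unstable and stay very close to a periodic orbit. The theorem says nothing about typical initial data, or about the diffusive motion between the equilibria that is seen in simulations \cite{SP,Sp}. For moderate $\alpha$, rigorous numerics in the spirit of \cite{SZ,HLM} remain the natural approach.

\end{document}
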